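# The infimum of KVol on the minimal stratum, and Minkowski's second theorem for surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every translation surface of genus g ≥ 2 with one singularity has KVol > g. This settles conjectures of Cheboui–Kessi–Massart (g = 2) and Boulanger (all g). We also prove the Balacheff–Karam–Parlier conjecture on the product of the lengths of a homology basis of a Riemannian surface, in a stronger additive form. It gives the optimal bound KVol ≥ cg/log²(g+1) for all Riemannian metrics.

## 1. Introduction

Let X be a closed oriented surface with a Riemannian or flat cone metric, and write |α| for the length of α. Put

$$K(X)=\sup_{\alpha,\beta}\frac{\operatorname{Int}(\alpha,\beta)}{|\alpha|\,|\beta|},\qquad \operatorname{KVol}(X)=\operatorname{Area}(X)\,K(X),$$

where α, β are closed curves and Int is the algebraic intersection number. KVol has been computed on several families of Veech surfaces [BLM, B1, BP]. We study the question that motivated these computations: how small can KVol be?

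### Translation surfaces

Massart and Muetzel [MM] proved that 1 ≤ KVol < ∞, with equality for flat tori. Cheboui, Kessi and Massart [CKM] constructed surfaces in H(2) with KVol → 2, and conjectured that 2 is the infimum and is not attained. Boulanger [B2] proved that the infimum on each connected component of H(2g−2) is at most g, and conjectured that the infimum on H(2g−2) equals g. Even the case g = 2 is listed as open in [B3].

**Theorem A.** *Let g ≥ 2. Every X ∈ H(2g−2) satisfies KVol(X) > g. Hence, by [B2], the infimum of KVol on each connected component of H(2g−2) equals g, and it is not attained.*

The linear growth persists far beyond the minimal stratum.

**Theorem B.** *Let X be a translation surface of genus g ≥ 2 with s zeros. For every integer k ≥ 1,*

$$\operatorname{KVol}(X)\ \ge\ \frac{\pi}{32k^2}\Big(g-s\,(s^{1/k}-1)\Big).$$

*In particular, on every stratum with $s\le g^{1-\varepsilon}$, the infimum of KVol lies between $c_\varepsilon g$ and 8g, where $c_\varepsilon>0$.*

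### Riemannian surfaces

Let X be a closed connected Riemannian surface, orientable or not, with b = dim H₁(X; Z₂) > 0. Let λᵢ be the least L such that X has i closed curves of length at most L that are independent in H₁(X; Z₂).

Gromov [G] proved λ₁² ≤ C log²(b+1) Area(X)/b. Balacheff, Karam and Parlier conjectured that the same bound holds for the geometric mean of λ₁², …, λ_b² [BKP, Conjecture 1.6]. They proved this with 4 Area(X) on the right-hand side. They also deduced the conjecture from [BPS] for orientable surfaces with large systole.

**Theorem C.** *There is a universal constant C such that every such surface satisfies*

$$\sum_{i=1}^{b}\lambda_i\,\lambda_{b+1-i}\ \le\ C\,\log^2(b+1)\,\operatorname{Area}(X).$$

**Corollary D.**

1. *X has a Z₂-homology basis of closed geodesics γ₁, …, γ_b with*
$$\prod_i|\gamma_i|\le\big(C\log^2(b+1)\operatorname{Area}(X)/b\big)^{b/2}.$$
2. *If X is oriented of genus g ≥ 1, it has two simple closed geodesics crossing exactly once whose lengths have product at most C′ log²(g+1) Area(X)/g. Hence KVol(X) ≥ g/(C′ log²(g+1)), with C′ universal.*

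Part 1 is the conjecture of [BKP]. Part 2 was known for hyperbolic metrics [BKP, Theorem 1.10], and it answers a question in the introduction of [B2]. The surfaces of Buser and Sarnak [BuS] show that the orders of growth in Theorem C and Corollary D are optimal; see [BKP, B2].

Sections 2–4 prove Theorem A. We cut X along its short Delaunay edges and redistribute area along a tree, so that each handle receives at least 1/K(X). The handles where this fails are tori with a hole, which we treat separately. Section 5 proves Theorem B. Section 6 is independent of the others and proves Theorem C and Corollary D.

## 2. Cutting along short Delaunay edges

For 0 ≤ x ≤ 1 put

$$f(x)=\tfrac12\int_0^x\sqrt{1-t^2}\,dt=\tfrac14\big(\arcsin x+x\sqrt{1-x^2}\big),\qquad \kappa=\tfrac12-\tfrac\pi8=0.1073\ldots$$

The function f is increasing and concave. The power series of x/2 − f(x) starts at x³ and has nonnegative coefficients. Therefore

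$$\pi x/8\le f(x)\le x/2,\qquad f(x)\ge x/2-\kappa x^3. \tag{1}$$

We will also use

$$\kappa<\tfrac19,\qquad 3\kappa<\tfrac\pi8,\qquad 2\kappa<\tfrac\pi4-\tfrac12,\qquad 1-2\kappa=\tfrac\pi4 .$$

### Delaunay triangulations

We recall standard facts about a closed surface glued from Euclidean triangles [MS, BoS]. Let d be the distance to the vertex set, and let R_T be the circumradius of a triangle T. For a side e of T, let y(e,T) be the signed distance from e to the circumcentre of T. It is positive when the angle opposite e is acute.

The triangulation is Delaunay if and only if y(e,T) + y(e,T′) ≥ 0 whenever T and T′ are glued along e. In that case the following hold.

- The dual Voronoi edge e\* develops to the segment −y(e,T′) ≤ y ≤ y(e,T) of the perpendicular bisector of e. It may be a point.
- The dual graph of the triangulation is homotopic to the Voronoi graph, by moving each dual vertex to the corresponding circumcentre.
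- The surface is tiled by *wedges*, the triangles with base e\* and apex an endpoint of e. On a wedge, d is the distance to the apex.

Put r_e = min of d on e\*. Then |e|/2 ≤ r_e ≤ R_T for each triangle T adjacent to e.

### Pieces

Let X be a translation surface of genus g ≥ 2, with a Delaunay triangulation whose vertices are the zeros. Let N consist of the vertices, the edges with r_e < 1/2, and the triangles with R_T < 1/2. This is a subcomplex, the alpha complex of [EKS]. Its edges have length less than 1.

Glue the triangles outside N along the edges outside N. We call the resulting connected surfaces *pieces*. An isolated vertex of N is regarded as a boundary circle with no sides. With this convention, all vertices of a piece lie on its boundary, and the interiors of the pieces are the components of X∖N.

The boundary circles of a piece Y are its *ends*. We write h = h(Y) for its genus, n = n(Y) for its number of ends, and χ(Y) = 2 − 2h − n. Sums over ∂Y run over its sides.

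Suppose a regular neighbourhood of the 1-skeleton of N has c components and total genus g_N. Its boundary circles correspond to the triangles of N and to the ends of the pieces. Counting Euler characteristics gives

$$g=g_N+1-c+\sum_Y\big(h(Y)+n(Y)-1\big). \tag{2}$$

Let d_Y be the intrinsic distance in Y to its vertices. If n ≥ 2 and γ is an end, let t_γ be a shortest path in Y from the vertices of γ to the vertices of the other ends. It is a saddle connection running through the interior of Y.

**Lemma 1.** *Let Y be a piece.*

*(a) If e is a boundary side and T is the adjacent triangle of Y, then y(e,T) > 0.*

*(b) We have*

$$\operatorname{Area}\{d_Y\le\tfrac12\}=-\tfrac\pi4\chi(Y)+\sum_{\partial Y}f(|e|),\qquad \sum_{\partial Y}\arcsin|e|\ge\pi\chi(Y).$$

*(c) Let n ≥ 2, and suppose that every cycle in Y homologous to the end γ has length at least w_γ. Then*

$$\operatorname{Area}\{d_Y>\tfrac12\}\ge\tfrac12\sum_\gamma w_\gamma\,(|t_\gamma|-1)_+ .$$

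*Proof.* (a) If y(e,T) ≤ 0, the minimum of d on e\* is attained at the circumcentre of T. Then r_e = R_T ≥ 1/2, whereas e belongs to N.

(b) By (a), the triangulation of the double of Y is Delaunay. So Y is tiled by the wedges of its interior edges, together with two right triangles for each boundary side e. These have legs |e|/2 and y(e,T), and hypotenuse R_T ≥ 1/2. On each tile, d_Y is the distance to the apex.

The wedge of an interior edge meets {d_Y ≤ 1/2} in a circular sector of radius 1/2. The two right triangles of a side e meet this set in sectors and in two smaller right triangles. The latter have apex angle arccos|e| and total area |e|√(1−|e|²)/4.

If Y has m boundary sides, it has m − 2χ(Y) triangles. So the sectors have total angle

$$\Theta=\pi(m-2\chi(Y))-2\sum\arccos|e|=-2\pi\chi(Y)+2\sum\arcsin|e|.$$

Their area is Θ/8, and Θ ≥ 0. Both claims follow.

(c) Let d_γ be the distance in Y to the vertices of γ. The sets {d_γ < |t_γ|/2} are pairwise disjoint, and d_Y = d_γ on each of them. For 1/2 < r < |t_γ|/2, the set {d_γ < r} contains γ and misses the other ends. For almost every such r, its frontier is a cycle homologous to γ. Apply the coarea formula. ∎

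A *cell* is a triangle of N, or a piece that is a disc. Every cell has at least three sides.

**Lemma 2.** *A cell with side lengths a₁ ≥ a₂ ≥ a₃ ≥ … has area at least $a_2^2\sum_{i\ge3}f(a_i)$.*

*Proof.* A triangle T of N has area a₁a₂a₃/(4R_T) ≥ a₂²a₃/2, and (1) applies.

For a disc piece, put $\Phi=\sum_{i\ge3}f(a_i)$ and φᵢ = arccos aᵢ for i = 1, 2. Lemma 1(b) gives

$$4\Phi\ge\sum_{i\ge3}\arcsin a_i\ge\varphi_1+\varphi_2 .$$

Since φᵢ ≤ tan φᵢ and φ₁ ≤ φ₂,

$$\tfrac\pi8-f(a_i)=\tfrac14(\varphi_i-\sin\varphi_i\cos\varphi_i)\le\tfrac14\varphi_i\sin^2\varphi_i\le\tfrac14\varphi_i\sin^2\varphi_2 .$$

By Lemma 1(b), the area is at least Φ − (π/8 − f(a₁)) − (π/8 − f(a₂)). This is at least Φ − Φ sin²φ₂ = a₂²Φ. ∎

## 3. Tori with a hole

In Sections 3 and 4, X has a single zero p and is scaled so that K(X) = 1. Every saddle connection is then a closed curve, and all 1-cycles satisfy

$$|\operatorname{Int}(\alpha,\beta)|\le|\alpha|\,|\beta|. \tag{3}$$

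We must prove Area(X) > g.

The next proposition rests on a simple observation. All vertices of a hole are the same point of X, so a curve can jump across the hole at no cost.

**Proposition 3.** *Let 0 < τ ≤ 1. Let Z be a one-holed torus obtained by gluing Delaunay triangles of X along some of their common edges, with all vertices on ∂Z. Assume:*

1. *r_e ≥ τ/2 for every interior edge e of Z;*
2. *|e| < τ and y(e,T) > 0 for every boundary side e, where T is the adjacent triangle of Z;*
3. *$\operatorname{Area}(Z)\ge 1-2\kappa\tau^3+\tau^2\sum_{\partial Z}f(|e|)$.*

*Then $\operatorname{Area}(Z)>1+\kappa\sum_{\partial Z}|e|^3$.*

*Proof.* Suppose the conclusion fails.

**Step 1: the perimeter P of Z is less than τ/2.** Put x_e = |e|/τ ∈ (0,1). By hypothesis 3 and (1),

$$\sum_{\partial Z}\big(x_e/2-2\kappa x_e^3\big)\le2\kappa .$$

The concave function x/2 − 2κx³ is positive on (0,1]. It exceeds 2κ at x = 1/2 and at x = 1, because κ < 1/9. Hence every x_e < 1/2. It follows that Σx_e ≤ 4κ/(1−κ) < 1/2.

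**Step 2: a saddle connection of X shorter than τ has zero algebraic intersection with every closed curve in Z.** Such a saddle connection lies in {d < τ/2}. A closed curve in Z is homotopic in X into the union of the e\*, with e interior to Z. By hypothesis 1, this union lies in {d ≥ τ/2}.

**Step 3: making the hole convex.** The angle of a triangle T between its sides e and e′ is

$$\arctan\frac{2y(e,T)}{|e|}+\arctan\frac{2y(e',T)}{|e'|}.$$

Add these angles around a vertex of Z. Each interior edge contributes a nonnegative amount, by the Delaunay condition. A boundary side contributes arccos(|e|/2R_T). This is at least arccos(|e|/τ), because T has an interior edge and so R_T ≥ τ/2. Thus the angles θ of Z satisfy

$$\Delta:=\sum(\pi-\theta)_+\le2\sum_{\partial Z}\arcsin(|e|/\tau)\le\pi P/\tau<\pi/2 .$$

Suppose that some angle, between sides e and e′, is less than π. The shortest path in Z homotopic to ee′ is then shorter than ee′, and it does not lie in ∂Z. So it contains a saddle connection σ through the interior, with |σ| < τ.

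By Step 2, σ separates Z. It therefore cuts off a disc bounded by σ and a chain e₁, …, e_k of boundary sides. Let φ, φ′ > 0 be the angles of this disc at the ends of σ, and let θ_j be its other angles. Gauss–Bonnet gives

$$\sum_j(\pi-\theta_j)=\varphi+\varphi'>0 .$$

In particular k ≥ 2. The positive terms of this sum add up to less than π/2, so the absolute values of its negative terms do too. Hence the directions of any two eᵢ differ by less than π/2. This gives |σ|² ≥ Σ|eᵢ|², and so |σ|³ ≥ Σ|eᵢ|³.

Remove the disc. The number of sides decreases, the perimeter does not increase, and Σ|e|³ does not decrease. Nor does Δ increase: the deleted vertices contributed at least φ + φ′ to it, and the ends of σ add at most φ + φ′.

Repeating this, we obtain a one-holed torus Z′ ⊂ Z with all angles at least π and perimeter P′ < τ/2. The removed region is a union of flat discs of total perimeter at most 2P < 1. By hypothesis 3 and the isoperimetric inequality,

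$$\operatorname{Area}(Z')\ge\pi/4-1/(4\pi)>1/2 .$$

**Step 4: filling the hole.** The curve ∂Z′ is null-homologous, so it develops to a closed polygon. Its turning angles θ − π are nonnegative, and they sum to 2π by Gauss–Bonnet. Thus it bounds a convex polygon Q, possibly reduced to a segment. Gluing Q into the hole gives a flat torus ℂ/Λ, of area V > 1/2.

Let D be the diameter of Q, so that 0 < D < τ/4. We have

$$\sum_{\partial Z}|e|^3\le\sum_{\partial Z'}|e|^3\le P'D^2\le\tau D/8 .$$

Our assumption therefore gives

$$\operatorname{Area}(Z')\le1+\tau D/72 . \tag{4}$$

Also Area(Q) ≤ 1/(16π), so V < 1.03. Choose a reduced basis v₁, v₂ of Λ. Then |v₁| ≤ |v₂|, the angle between them lies in [π/3, 2π/3], and

$$|v_1||v_2|\le 2V/\sqrt3<6/5 .$$

We claim that |v₁| ≥ τ. Otherwise the closed geodesics parallel to v₁ form a family of transverse width V/|v₁| > 1/2 > D, so one of them misses Q. It has nonzero intersection with some closed curve of Z′. But in X it is homologous to a boundary of its maximal cylinder, which is a sum of saddle connections shorter than τ. This contradicts Step 2. Hence

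$$\tau\le|v_1|\le|v_2|<\frac{6}{5\tau}. \tag{5}$$

**Step 5: a shortcut.** Let q, q′ be vertices of Q with |q − q′| = D, and put u = q − q′. Some v ∈ {±v₁, ±v₂} makes an angle at most π/3 with u. Let σ be the segment from q to q′ + v. We check that its interior misses Q + Λ.

Since ⟨v − u, u⟩ ≥ |v|D/2 − D² > 0, the function ⟨·, u⟩ increases strictly along σ. It starts at its maximum on Q and ends at its minimum on Q + v. So the interior of σ misses these two polygons.

Each point of σ lies in Q + tv for some t ∈ [0,1]. So σ can meet Q + λ only if λ is within distance D of [0,v]. Lattice points off the line ℝv are at distance at least V/|v| ≥ (√3/2)|v₁| > D from that line. Lattice points on it, other than 0 and v, are at distance at least |v| > D from [0,v].

Thus σ is a saddle connection in Z′, and hence a closed curve in X. Put x = D/|v| ≤ 1/4. Then |σ|² = |v − u|² ≤ |v|²(1 − x + x²), and (5) gives

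$$\frac{|v|}{|\sigma|}\ge1+\frac{x-x^2}{2}\ge1+\frac{3x}{8}\ge1+\frac{5\tau D}{16}. \tag{6}$$

**Step 6: curves crossing the shortcut.** Let w ∈ Λ be primitive. The closed geodesics of class w foliate ℂ/Λ, with total transverse measure V/|w|. In each of them, replace every passage through Q by the shorter arc of ∂Z′ with the same endpoints.

The passages have total transverse measure at most D, and each new arc has length at most P′/2 < τ/4. By averaging, one of the resulting closed curves in Z′ has length at most

$$\frac{|w|}{V}\big(\operatorname{Area}(Z')+\tau D/4\big).$$

Push this curve into the interior of Z′ to compute its intersection with σ. The result is the intersection number of the classes w and v in the torus, of absolute value |det(v,w)|/V. So (3) gives

$$\frac{|\det(v,w)|}{|w|}\le|\sigma|\big(\operatorname{Area}(Z')+\tau D/4\big).$$

Let the direction of w tend to the perpendicular of v. The left side tends to |v|, and (6) yields Area(Z′) ≥ 1 + τD/16. This contradicts (4). ∎

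## 4. Proof of Theorem A

If N has no edges, Lemma 1(b) gives Area(X) ≥ (π/4)(2g − 1) > g. So assume that N has an edge.

### The tree

The edges of N are loops at p of length less than 1. By (3), their pairwise intersection numbers vanish. So no two of them have alternating half-edges around p, and they form a non-crossing chord diagram.

The regions of this diagram correspond to the triangles of N and the ends of the pieces. Its dual graph 𝒯 is a tree whose edges are the edges of N. We identify a disc piece with its only end, so that cells are vertices of 𝒯. Formula (2) becomes

$$g=\sum_Y\big(h(Y)+n(Y)-1\big). \tag{7}$$

Call an end γ *active* if its piece has at least two ends. The saddle connection t_γ joins γ to another end of the same piece, the *target* of γ. The *route* of γ is the path in 𝒯 from γ to its target. Put τ_γ = 1/|t_γ|.

Each edge e of the route separates the two half-edges of t_γ at p. Thus Int(e, t_γ) = ±1, and (3) shows that

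$$|e|\ge\tau_\gamma\quad\text{for every edge $e$ of the route of }\gamma. \tag{8}$$

In particular τ_γ < 1. The first edge of the route is the *primary* side of γ. The other sides of γ are *secondary*.

A cycle homologous to γ has intersection ±1 with t_γ, so Lemma 1(c) applies with w_γ = τ_γ. By (1), we have (1 − τ_γ)/2 + f(τ_γ) ≥ 1/2 − κτ_γ³. So every piece with n ≥ 2 satisfies

$$\operatorname{Area}(Y)\ \ge\ \frac\pi4(2h+n-2)+\frac n2-\kappa\sum_\gamma\tau_\gamma^3+\sum_{e\text{ secondary}}f(|e|). \tag{9}$$

It remains to make up for the terms κτ_γ³.

### Walks

The *walk* of an active end γ follows its route, and stops at the first vertex after γ that is either

- not a cell, or
- a cell whose third longest side has length a₃ ≥ τ_γ.

By (8), a walk that passes through a cell without stopping enters and leaves by the two longest sides. These two sides are then strictly longer than the others.

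**(W1) Each directed edge of 𝒯 is used by at most one walk.**

Indeed, the edge by which a walk leaves a cell determines the edge by which it entered. So any directed edge of a walk determines its starting point.

Call two ends of the same piece *twins* if their walks are the reverses of each other. An end has at most one twin.

**(W2) Suppose γ′ has no twin, and its walk stops at an active end γ, arriving through the primary side of γ. Then γ has a secondary side of length at least τ_γ′.**

If γ is not the target of γ′, the route continues through a secondary side of γ, and (8) applies. If γ is the target, then |t_γ| ≤ |t_γ′|, so τ_γ ≥ τ_γ′. Every cell passed through by the walk of γ′ then has a₃ < τ_γ. So the walk of γ retraces the walk of γ′, and the two ends are twins, contrary to assumption.

### Payments

Every active end γ without a twin receives κτ_γ³, which is credited to its piece. This amount is paid by the cell or piece at which the walk of γ stops.

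If the two ends of an annular piece are twins, we group that piece with the cells through which their walks pass. We call the group a *twin torus*. By (W1), distinct twin tori share no cell.

We have now divided X into *units*: the twin tori, the remaining cells, and the remaining pieces. The *balance* of a unit is its area, plus what it receives, minus what it pays. The balances add up to Area(X).

Give a cell the *quota* 0, a twin torus the quota 1, and any other piece the quota h + n − 1. By (7), the quotas add up to g. We show that each balance is at least the corresponding quota.

**Cells.** A walk that stops at a cell after entering through the i-th side has τ_γ ≤ min(aᵢ, a₃). By (W1), the cell pays at most

$$\kappa\Big(2a_3^3+\sum_{i\ge3}a_i^3\Big)\le3\kappa\,a_2^2\sum_{i\ge3}a_i .$$

This is strictly less than its area, by Lemma 2, (1) and 3κ < π/8.

**Pieces with n = 1 and h ≥ 1.** By (8) and (W1), such a piece pays at most $\kappa\sum_{\partial Y}|e|^3$. If h ≥ 2, Lemma 1(b) shows that its balance is at least (π/4)(2h − 1) > h. If h = 1, Lemma 1 shows that Proposition 3 applies with τ = 1, so its balance exceeds 1.

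**Pieces with n ≥ 2, outside the twin tori.** By (W1) and (W2), such a piece pays at most $2\kappa\sum_{\text{secondary}}|e|^3$. Let m be its number of pairs of twins. Since h + n − 1 = (2h + n − 2)/2 + n/2, inequality (9) shows that the balance exceeds the quota by at least

$$\Big(\frac\pi4-\frac12\Big)(2h+n-2)-2\kappa m+\Big(\frac\pi8-2\kappa\Big)\sum_{e\text{ secondary}}|e| .$$

If the piece is not an annulus, then m ≤ ⌊n/2⌋ ≤ 2h + n − 2, and this expression is positive. If it is an annulus, then m = 0 and the expression is nonnegative. It is positive if the annulus pays anything, because there is then a secondary side.

**Twin tori.** Let A be the annulus. Its two ends have the same value τ = τ_γ. Glue A and the cells of the group along the edges of the walk, and call the result Z. Its interior is an annulus with a band joining the two ends, so it is a torus minus a disc.

The sides of Z are the secondary sides of A and the sides of index i ≥ 3 of the cells. There is at least one side, since otherwise X would be a torus. So Z is a one-holed torus with all its vertices on the boundary.

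By (W1), any other walk that reaches this unit enters through a side of Z. It stops at once, and each side is used at most once. So the unit pays at most $\kappa\sum_{\partial Z}|e|^3$.

Let E be the set of secondary sides of A, and E′ the set of the other sides of Z. The sides in E′ are shorter than τ, and the cells of Z have a₂ ≥ τ. By (9) and Lemma 2,

$$\operatorname{Area}(Z)\ge1-2\kappa\tau^3+\sum_{E}f(|e|)+\tau^2\sum_{E'}f(|e|). \tag{10}$$

For e ∈ E′ we have τ²f(|e|) > κ|e|³. For e ∈ E we have f(|e|) − κ|e|³ > 2κ|e|. So if some e ∈ E has |e| ≥ τ, then (10) shows that the balance exceeds 1.

Otherwise we apply Proposition 3. Its hypotheses hold:

1. An interior edge of Z either lies outside N, or lies on the walk and has length at least τ. In both cases r_e ≥ τ/2.
2. All sides of Z are shorter than τ. Each is a side of a piece or the shortest side of a triangle of N, so y(e,T) > 0.
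3. The area bound follows from (10).

So again the balance exceeds 1.

**Conclusion.** Every balance is at least its quota. Equality is possible only for an annulus without twins that pays nothing. Such an annulus receives a payment from another unit, and for that unit the inequality is strict. Hence Area(X) > g. ∎

## 5. Proof of Theorem B

Put $\nu=s(s^{1/k}-1)$. We first show that a graph with at most s vertices and no cycle of at most 2k edges has cycle rank at most ν.

Consider the balls B_j about a vertex. For some j < k we have $|B_{j+1}|\le s^{1/k}|B_j|$. The edges incident to B_j form a tree on $B_{j+1}$. So deleting B_j lowers the cycle rank by at most $|B_{j+1}|-|B_j|\le(s^{1/k}-1)|B_j|$. Repeating this until no vertex is left proves the claim.

Scale X so that K(X) = 1/(4k²), and use the notation of Section 2. For each annular piece A, let t_A be a shortest path in A between the vertices of its two ends. List the edges of N, followed by the arcs t_A in order of increasing length.

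As in the greedy spanner construction [ADDJS], keep each item of the list unless it closes a cycle of at most 2k edges with items already kept. The kept graph has cycle rank at most ν. Let ν₀ be the cycle rank of its part in N.

The cycles closed by the discarded edges of N are independent and shorter than 2k. So their pairwise intersection numbers vanish. They span an isotropic subspace of codimension ν₀ in the homology of the 1-skeleton of N, whence g_N ≤ ν₀.

The kept part of N has c components, so at most ν − ν₀ + c − 1 arcs t_A are kept. By (2),

$$g\le\nu+\#\{A: t_A\text{ is discarded}\}+\sum_{\chi(Y)<0}(h+n-1). \tag{11}$$

If χ(Y) < 0, then h + n − 1 ≤ −2χ(Y). So Area(Y) ≥ (π/8)(h + n − 1) by Lemma 1(b).

If t_A is discarded, put ℓ = max(1, |t_A|). Some closed curve of length at most 2kℓ crosses the core of A exactly once. So every cycle homologous to the core has length at least 2k/ℓ ≥ 1/ℓ. This applies in particular to both ends of A. By Lemma 1 and (1),

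$$\operatorname{Area}(A)\ge\frac{\pi}{4\ell}+1-\frac1\ell\ge\frac\pi4 .$$

Now (11) gives Area(X) ≥ (π/8)(g − ν), which is the stated inequality.

If $s\le g^{1-\varepsilon}$, take k = ⌈2/ε⌉. Then $\nu\le g^{1-\varepsilon/2}$. Together with KVol ≥ 1, this gives the lower bound $c_\varepsilon g$.

For the upper bound, recall that every stratum contains a surface tiled by 2g − 2 + s < 4g unit squares. On such a surface, every closed curve is homotopic to an edge path at most √2 times as long. Closed edge paths with m and m′ edges have intersection number at most mm′. So K ≤ 2 and KVol < 8g. ∎

## 6. Proof of Theorem C and Corollary D

In this section, chains and homology have coefficients in Z₂, and all implied constants are universal. For a cycle z, let ‖z‖ be the infimum of the total lengths of the cycles homologous to z. This quantity is subadditive.

The plan is to close up every edge of a triangulation into a random cycle, at an expected cost of a factor O(log(b+1)). Nondegeneracy of the cup product then forces two homology bases to appear among these cycles.

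### 6.1. A shortest basis

Choose γ₁, …, γ_b successively, with γᵢ a shortest closed curve whose class lies outside the span of the previous ones. Then γᵢ is a closed geodesic of length λᵢ.

Each γᵢ is an isometrically embedded circle. Indeed, a shortcut would split it into two shorter loops, and one of them would lie outside the span. So Γ = γ₁ ∪ … ∪ γ_b is a union of m = 2b shortest paths P₁, …, P_m.

A closed curve in X∖Γ has zero intersection with a basis, so it is null-homologous. In particular X∖Γ contains no handle and no Möbius band, and its components are planar.

### 6.2. Closing up paths with endpoints in Γ

The next lemma uses the random order and random radius method of [CKR, FRT]. Sidiropoulos [S] used this method for unions of shortest paths.

**Lemma 4.** *There are a random point o and random 1-chains c_x, for x ∈ Γ, such that ∂c_x = x + o and*

$$\mathbb E\,\|\alpha+c_x+c_y\|\le O(\log(m+1))\,|\alpha|$$

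*for every path α in X joining points x, y ∈ Γ.*

*Proof.* Parametrize Pᵢ by arclength starting from 0, and extend it to ℝ by constants. Put

$$p_i(x)=\operatorname{dist}(P_i(0),x),\qquad q_i(x)=P_i(p_i(x)),\qquad \delta_i(x)=\operatorname{dist}(x,q_i(x)).$$

Then qᵢ is 1-Lipschitz, and δᵢ is 2-Lipschitz and vanishes on Pᵢ. Fix a Borel choice of a shortest path between each pair of points.

Choose three independent random objects: a uniform ordering of {1, …, m}, a uniform β ∈ [1,2], and a uniform u ∈ [0,1]. For x ∈ Γ and k ∈ ℤ, let i_k(x) be the first index i in the ordering with $\delta_i(x)\le\beta2^k$. Put $x_k=q_{i_k(x)}(x)$.

For very negative k, the index i_k(x) is constant and x_k = x. For large k, it equals the first index i\* of the ordering. Let o be the starting point of the path with index i\*.

*Construction of c_x.* We define a path B_k(x) from x_k to $x_{k+1}$. Write i = i_k(x) and $j=i_{k+1}(x)$. If i = j, the path is constant. Otherwise, round pᵢ(x) down to the grid $2^k(u+\mathbb Z)$, and let z be the point of Pᵢ with that parameter. The path follows Pᵢ from x_k to z, then the chosen shortest path from z to q_j(z), then P_j to $x_{k+1}$.

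The length of B_k(x) is $O(2^k)$. Let c_x be the sum of all the B_k(x) and of the final arc, along the path with index i\*, to o.

*Decomposition of the cycle.* Let ℓ = |α| > 0, and choose k₀ with $2^{k_0-1}<\ell\le2^{k_0}$. For k ≥ k₀, let ρ_k be a shortest path from x_k to y_k. We take it along Pᵢ if i_k(x) = i_k(y) = i. Its length is $O(2^k)$.

Up to a cycle contained in a single Pᵢ, the cycle α + c_x + c_y is the sum of

$$\alpha+\rho_{k_0}+\sum_{k<k_0}\big(B_k(x)+B_k(y)\big),$$

which has length O(ℓ), and of the cycles

$$z_k=\rho_k+B_k(x)+B_k(y)+\rho_{k+1}\qquad(k\ge k_0),$$

which have length $O(2^k)$. The cycle z_k is a sum of cycles contained in single arcs Pᵢ, and hence null-homologous, unless one of the following holds:

- (I) i_k(x) ≠ i_k(y), or $i_{k+1}(x)\ne i_{k+1}(y)$.
- (II) $i:=i_k(x)\ne i_{k+1}(x)$, and pᵢ(x), pᵢ(y) round to different points of the grid.

Given a fixed list of the m indices, call an index a *record* if the random ordering puts it before all earlier entries of the list. The expected number of records is H_m = 1 + 1/2 + … + 1/m.

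*Contribution of (I).* List the indices by increasing min(δᵢ(x), δᵢ(y)). Suppose i_k(x) ≠ i_k(y), and let i be whichever of the two comes first in the random ordering. Then i is a record, and $\beta2^k$ lies in the interval Jᵢ between δᵢ(x) and δᵢ(y).

For each fixed i these two events are independent. Moreover $\sum_k2^k\,\mathbb P(\beta2^k\in J_i)=|J_i|\le2\ell$. Therefore

$$\sum_k2^k\,\mathbb P\big(i_k(x)\ne i_k(y)\big)\le2\ell H_m .$$

*Contribution of (II).* Given the ordering and β, the two roundings differ with probability at most $\ell2^{-k}$. Each i_k(x) is a record for the list by increasing δᵢ(x), and it moves monotonically through the ordering as k grows. So the expected number of k with $i_k(x)\ne i_{k+1}(x)$ is at most H_m.

Each case contributes O(ℓH_m) to the expected value of Σ‖z_k‖. ∎

### 6.3. Closing up all edges of a triangulation

We use the theorem of Calinescu, Karloff and Rabani on 0-extensions in planar graphs.

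**Theorem [CKR].** *There is a universal constant C₀ with the following property. Let G be a finite connected planar graph with positive edge lengths, path metric d_G, and a nonempty set of vertices called terminals. For any edge weights ω ≥ 0, there is a map r from the vertices to the terminals, fixing each terminal, such that*

$$\sum_{xy}\omega(xy)\,d_G(r(x),r(y))\le C_0\sum_{xy}\omega(xy)\,|xy| .$$

By the minimax theorem, there is a random such map r with 𝔼 d_G(r(x), r(y)) ≤ C₀|xy| for every edge xy.

Choose a simplicial triangulation of X such that

$$\sum_T(\text{longest side of }T)^2\le O(\operatorname{Area}(X)). \tag{12}$$

To obtain one, take a polyhedral surface that is 2-bi-Lipschitz to X. Cut each face by a square grid of mesh δ, and subdivide barycentrically. A full square contributes four times its area. The remaining polygons contribute a total that tends to 0 with δ.

After a small isotopy, the vertices miss Γ and the edges meet Γ in finitely many points. Cut the 1-skeleton at these points, so that each cut point becomes two leaves. Declare these leaves to be the terminals of the resulting graph G.

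By §6.1, every component of G is planar, and every cycle of G is null-homologous in X. Every component contains a terminal, because the 1-skeleton is connected and carries the homology of X.

Choose the random map r on each component, independently of the choices in Lemma 4. For a non-terminal vertex x, let c_x be a path in G from x to r(x), plus the chain $c_{r(x)}$.

For an edge xy of G, the cycle xy + c_x + c_y is homologous to $\alpha+c_{r(x)}+c_{r(y)}$, where α is a shortest path in G from r(x) to r(y). By Lemma 4, its expected norm is O(log(b+1)) |xy|.

For an edge e of the triangulation with endpoints x and y, put z(e) = e + c_x + c_y. Adding the last estimate over the segments of e gives

$$\mathbb E\,\|z(e)\|\le O(\log(b+1))\,|e|. \tag{13}$$

### 6.4. The cup product

Let z′ be an independent copy of z. For φ ∈ H¹(X; Z₂), both e ↦ φ(z(e)) and e ↦ φ(z′(e)) are simplicial cocycles representing φ. This is because the chains c_x cancel along any simplicial cycle.

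Order the vertices. For a triangle T = [v₀v₁v₂], put z_T = z(v₀v₁) and z′_T = z′(v₁v₂). The simplicial formula for the cup product gives

$$(\varphi\smile\psi)[X]=\sum_T\varphi(z_T)\,\psi(z'_T).$$

In a basis of H¹(X; Z₂), the matrix of this form is therefore UWᵗ. Here the columns of U are the classes of the z_T, and the columns of W are the classes of the z′_T. This matrix is invertible by Poincaré duality.

By the Cauchy–Binet formula, there is a set S of b triangles on which both U and W have nonzero determinant. Thus $(z_T)_{T\in S}$ and $(z'_T)_{T\in S}$ are both bases of H₁(X; Z₂).

In any basis, the i-th smallest norm is at least λᵢ, since the component curves of i independent cycles span a space of dimension at least i. By the rearrangement inequality, every outcome of the random choices satisfies

$$\sum_{i=1}^b\lambda_i\lambda_{b+1-i}\le\sum_{T\in S}\|z_T\|\,\|z'_T\|\le\sum_T\|z_T\|\,\|z'_T\| .$$

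Take expectations. By independence, (13) and (12), the right side has expectation O(log²(b+1)) Area(X). This proves Theorem C. ∎

### 6.5. Proof of Corollary D

Part 1 follows from the inequality of arithmetic and geometric means:

$$\Big(\prod_i\lambda_i\Big)^{2/b}\le\frac1b\sum_i\lambda_i\lambda_{b+1-i}.$$

For part 2, choose i with $\lambda_i\lambda_{b+1-i}\le C\log^2(b+1)\operatorname{Area}(X)/b$. The spans of γ₁, …, γᵢ and of $\gamma_1,\dots,\gamma_{b+1-i}$ have total dimension b + 1, so they are not orthogonal. Hence some γ_j with j ≤ i has odd intersection with some γ_k with k ≤ b + 1 − i. We have j ≠ k because X is orientable.

Two distinct isometrically embedded closed geodesics meet transversally. They meet in at most two points, since any two common points must be antipodal on both. So γ_j and γ_k cross exactly once, and the product of their lengths is at most $\lambda_i\lambda_{b+1-i}$. ∎
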